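\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\sL}{\mathsf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\rd}{\mathrm d}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Harm}{Harm}

\title{Creep of the Two-Dimensional Elastic Manifold}
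\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper proves the creep law for an infinite two-dimensional elastic interface in a three-dimensional random medium. At any positive temperature, a small force $f$ moves the interface at speed $\exp(-f^{-1+o(1)})$ if the disorder is of random-field type. For fractional Brownian disorder of index $H\le 1/2$, the creep exponent is $2/(3-2H)$. This confirms the scaling formula of Ioffe, Vinokur and Nattermann along a line of universality classes. For short-range disorder, whose roughness exponent is unknown, we place the speed between two stretched exponentials. In particular the interface moves under every small force, yet its linear mobility is zero.

The main step is to show that large barriers exist. We prove that every state of nearly minimal free energy is correlated with the disorder lying ahead of it, and that an interface meeting no barrier would reach such a state before seeing that disorder.
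\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Slow motion in a disordered landscape.}
An interface which is flattened by its elasticity and bent by impurities has many metastable positions. The standard model of this situation is the elastic manifold. Ben Arous, Bourgade and McKenna \cite{BBM} computed the mean number of its local minima, on a fixed lattice and as the number $N$ of transverse directions diverges, and located a glassy phase. As they recall, the physical interest of this landscape lies in the response to an applied force, and ultimately in finite $N$. At zero temperature, a small force does not move the manifold. At positive temperature it produces a very slow motion, called \emph{creep}.

The speed of this motion was predicted in the 1980s \cite{IV,Nat,FGLV}. Let $d$ be the internal dimension and $\zeta$ the roughness exponent at equilibrium. Competing states of a piece of size $R$ are $R^\zeta$ apart, and their energies differ by $R^{d-2+2\zeta}$. Suppose that the barriers between them are of this order too. A force $f$ supplies the energy $fR^{d+\zeta}$, so it overcomes the barriers beyond the scale $f^{-1/(2-\zeta)}$. The Arrhenius law at that scale gives the \emph{creep law}
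\begin{equation}\label{eq:creep}
 v(f)\approx\exp(-f^{-\mu}),\qquad \mu=\frac{d-2+2\zeta}{2-\zeta}.
\end{equation}
This argument makes two assumptions. The barriers must scale like the energy differences, and typical barriers, rather than rare ones, must set the speed of an infinite system.

We treat the case $d=2$, $N=1$ of a domain wall in three-dimensional space. Our main result, Theorem \ref{thm:LR}, proves \eqref{eq:creep} for random-field disorder and for a family of power-law correlated disorders. Theorem \ref{thm:SR} proves stretched-exponential bounds on both sides for short-range disorder. These models have neither a transfer matrix nor exact formulas. The proofs use monotonicity, the statistical tilt symmetry, and Gaussian calculus.

\subsection{Barriers from causality.}
To bound the speed from above we look for a ceiling which the interface, equilibrated below it, almost never approaches. We start with a flat ceiling and raise it wherever the interface comes close. This procedure only reads the disorder below the ceiling, and it can only lower the free energy. If it raises the ceiling on a whole macroscopic square, it therefore produces a state of nearly minimal free energy, a short distance above which the disorder is still unexplored.

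We show that there is no such state. Add to the potential at each height a small average of the noise lying further up. By Gaussian interpolation, the free energy changes at a rate given by the probability that two Gibbs samples are far apart at a site. We bound this probability from below (Proposition \ref{prop:droplet}). It follows that \emph{all} states of nearly minimal free energy have a biased noise ahead of them (Proposition \ref{prop:bias}). Unexplored noise is unbiased, so the procedure must stop, and the final ceiling is a barrier.

\subsection{Crossing the barriers.}
The lower bound on the speed is an induction on scales. If small squares equilibrate in a given time, then a large square moves in a comparable time under a suitable auxiliary force. Removing this force costs the exponential of the work that it does. The interface thus has a small chance to advance without help, and by monotonicity one success is enough.

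Both bounds are first proved in a finite box. A single renormalization argument, which controls the rare regions, carries them to infinite volume and infinite time.

We state the results in Section \ref{sec:results}. Section \ref{sec:box} contains the renormalization and Section \ref{sec:eq} the equilibrium estimates. The upper and lower bounds on the speed are proved in Sections \ref{sec:upper} and \ref{sec:lower}.

\subsection*{Notations.}
For functions on $\Z^2$ we write $\Delta u(x)=\sum_{x'\sim x}(u(x')-u(x))$ and $\|u\|$ for the supremum norm. The Dirichlet form, summed over unoriented edges, is $\langle\nabla u,\nabla s\rangle$, and $|\nabla s|^2=\langle\nabla s,\nabla s\rangle$. Let $\Lambda_R=\{x:|x|_\infty<R\}$. For $\Lambda\subset\Lambda_R$, the inverse of $-\Delta$ with zero boundary values is $G_\Lambda$; it satisfies $0\le G_\Lambda\le C\log R$. The function which is harmonic in $B$ and equal to $u$ elsewhere is $\Harm_Bu$. Standard facts on planar random walk can be found in \cite{LL}.

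We write $\Ent(\cdot\mid\cdot)$ for relative entropy. Constants $c,C$ may depend on the law of the disorder and on a small parameter $\epsilon$. The symbol $\sL$ denotes a power of $\log R$ which may change from line to line, and $R$ is always large. A quantity is \emph{negligible} if it is $O(R^{-p})$ for every $p$, uniformly over $\Lambda\subset\Lambda_R$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

\section{Main results}\label{sec:results}

\subsection{The driven elastic manifold.}
To a height function $u:\Z^2\to\R$ associate the formal Hamiltonian
\begin{equation}\label{eq:ham}
 \mathcal H[u]=\frac12|\nabla u|^2+\sum_xV_x(u(x))-f\sum_xu(x).
\end{equation}
This is the Hamiltonian of \cite{BBM} with $d=2$ and $N=1$, on the infinite lattice, with the mass replaced by a force $f$. The potentials are built from independent white noises $W_x$ on $\R$:
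\begin{equation}\label{eq:V}
 V_x(y)=\int_\R\big(K(y-s)-K(-s)\big)\,W_x(\rd s).
\end{equation}
We take continuous versions, and consider two types of kernels.
\begin{itemize}
\item[(LR)] $K(y)=\beta y^{H-1/2}\one_{y>0}$, with $\beta>0$ and $0<H\le1/2$. Then $V_x$ is a fractional Brownian motion of index $H$ \cite{MVN}. For $H=1/2$ the pinning force $-V_x'$ is a white noise. This is \emph{random-field} disorder.
\item[(SR)] $K\ge0$ is smooth, not identically zero, and compactly supported in $[0,\infty)$. Up to an additive constant, $V_x$ is then stationary with finite range. This is \emph{random-bond} disorder. In this case we set $H=-1/2$.
\end{itemize}
Put $H_+=\max(H,0)$, so that $\Var V_x(y)\le C|y|^{2H_+}$, and
\begin{equation}\label{eq:zeta}
 \zeta=\frac1{2-H_+},\qquad\text{so that}\qquad 1+\zeta H_+=2\zeta .
\end{equation}

The interface evolves by heat-bath dynamics. Each site $x$ has a Poisson clock of rate one. When it rings, $u(x)$ is resampled from its conditional Gibbs law
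\begin{equation}\label{eq:heatbath}
 p_{x,m}(\rd y)\propto e^{-2(y-m)^2-V_x(y)}\rd y,\qquad m=\frac14\Big(f+\sum_{x'\sim x}u(x')\Big).
\end{equation}
We have set the temperature and the stiffness to one. This is no restriction, since other values can be absorbed in $K$ and $f$ by rescaling the heights.

\subsubsection*{History.}
Formula \eqref{eq:creep} is due to Ioffe and Vinokur \cite{IV} and Nattermann \cite{Nat}, and was extended to vortex lattices in \cite{FGLV}. Chauve, Giamarchi and Le Doussal \cite{CGL} recovered it from the functional renormalization group near $d=4$. It was observed for magnetic domain walls with $d=1$ in \cite{Lem}; see \cite{FFGKR} for a review. The hypothesis on barriers goes back to Villain \cite{Vil} and to Huse and Henley \cite{HH}, and it has been disputed \cite{MG}.

The rigorous work closest to ours is of two kinds. For the statics, Dembin, Elboim, Hadas and Peled \cite{DEHP} bounded the roughness of ground states in short-range disorder, and Dembin, Elboim and Peled \cite{DEP} determined it in fractional Brownian disorder. In our setting the roughness exponent is $\zeta$ in case (LR), and is at most $\zeta$ in case (SR). For the statics as $N\to\infty$, see \cite{BK} and its references. For the dynamics, the results concern zero temperature. Dirr, Dondl and Scheutzow \cite{DDS} proved pinning by obstacles, Dondl and Scheutzow \cite{DS} proved ballistic motion under a large force, and Bodineau and Teixeira \cite{BT} gave a finite-size criterion for ballistic motion in a discrete model. We know of no earlier proof, for $d=2$ and positive temperature, that the speed at small force is positive or that it is $o(f)$.

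\subsubsection*{Results.}
Let $u_t$ be the dynamics started from $u_0=0$, and set
\[
 v^-(f)=\liminf_{t\to\infty}\frac{u_t(0)}t,\qquad v^+(f)=\limsup_{t\to\infty}\frac{u_t(0)}t.
\]

\begin{thm}\label{thm:LR}
Assume \textup{(LR)}, and let
\[
 \mu=\frac{2\zeta}{2-\zeta}=\frac2{3-2H}.
\]
For every $\epsilon>0$ there is $f_0>0$ such that, for each $f\in(0,f_0)$, almost surely
\[
 \exp(-f^{-\mu-\epsilon})\le v^-(f)\le v^+(f)\le\exp(-f^{-\mu+\epsilon}).
\]
In particular, the creep exponent of the random-field interface is $1$.
\end{thm}

\begin{thm}\label{thm:SR}
Assume \textup{(SR)}. For every $\epsilon>0$ there is $f_0>0$ such that, for each $f\in(0,f_0)$, almost surely
\[
 \exp(-f^{-2/3-\epsilon})\le v^-(f)\le v^+(f)\le\exp(-f^{-2/45+\epsilon}).
\]
\end{thm}

\begin{rem}
Both theorems hold at every temperature and for arbitrarily weak disorder, so these interfaces have no phase with linear response. Theorem \ref{thm:SR} does not identify the random-bond creep exponent, which should be close to $0.52$, and we do not prove that $v^-=v^+$.
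\end{rem}

Several tools in the proofs are borrowed. The tilt symmetry and its consequence for thermal fluctuations are from \cite{SVBO}. Its combination with Gaussian concentration follows \cite{DEHP,DEP}, and Lemma \ref{lem:height} is a positive-temperature form of their localization bounds. The renormalization is in the spirit of \cite{BT}, and the removal of the auxiliary force is a variant of the Holley--Stroock perturbation argument \cite{HS}.

\section{Reduction to a finite box}\label{sec:box}

We attach a uniform variable to each ring and perform the update \eqref{eq:heatbath} with the quantile function. This constructs all our dynamics on one probability space. We allow forces which depend on $x$. The dynamics \emph{in $\Lambda$ with data $\Phi(t,x)$} equals $\Phi$ at its starting time, and at all times outside $\Lambda$. We use three properties throughout.

\emph{Monotonicity.} The law $p_{x,m}$ is stochastically increasing in $m$. Hence the dynamics is increasing in the initial condition, the boundary values and the force. Finite-volume Gibbs measures, possibly conditioned to lie below a ceiling, satisfy the FKG inequality. They are stochastically increasing in the boundary values, the force and the ceiling \cite{Pre}.

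\emph{Tilt symmetry.} Let $g:\Z^2\to\R$ be deterministic. The substitution $u\mapsto u-g$ changes the force $f$ to $f+\Delta g$, and the potentials to $V_x(\cdot+g(x))$. Up to additive constants, the new potentials have the same law as the old ones. Similarly, $u\mapsto-u$ reverses the force and preserves the law of the disorder.

\emph{One-site bound.} For deterministic $m$ and $a\ge1$, with probability at least $1-Ce^{-ca^2}$,
\begin{equation}\label{eq:onesite}
 p_{x,m}(|y-m|>a)\le e^{-a^2}.
\end{equation}
Indeed, $\sup_y|V_x(m+y)-V_x(m)|/(1+|y|)$ has Gaussian tails and a law which does not depend on $m$. If it is at most $ca$ and $a$ is large, then \eqref{eq:onesite} follows from \eqref{eq:heatbath}.

\begin{defn}
Consider the dynamics in $\Lambda$ with force $f$ and data $\Phi(t,x)=vt$. Let $q(R,f,v,h,T)$ be the maximum over $\Lambda\subset\Lambda_R$ of the probability that $u_t(x)>vt+h$ for some $x$ and some $t\le T$. The probability is over both the disorder and the dynamics.
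\end{defn}

\begin{prop}\label{prop:criterion}
Let $R$ be large, $|f|\le1$, $|v|\le1/2$, $1\le h\le R$ and $10h\le T\le e^{R^2}$. If $q(R,f,v,h,T)\le R^{-4000}$, then almost surely
\[
 v^+(f-5h/R^2)\le v+2h/T.
\]
\end{prop}

\begin{proof}
\textbf{Step 1 (patching).} In this step and the next, $R,f,v,h,T$ are arbitrary with $f\le1$ and $|v|\le1$. Write $q=q(R,f,v,h,T)$, $f'=f-4h/R^2$ and $v'=v+h/T$. Let $u$ be the dynamics in $\Lambda\subset\Lambda_{\bar R}$ with force $f'$ and data $v't$, up to time $MT$. Given a function $g$ with $\Delta g\le0$ and $g\ge h$ on $\{|x|_\infty\le\bar R\}$, define the barrier
\[
 \Phi(t,x)=g(x)+vt+(\lfloor t/T\rfloor+1)h.
\]
For $z\in\Lambda$ and an integer $0\le m<M$, consider the dynamics in $\Lambda\cap(z+\Lambda_R)$ during $[mT,(m+1)T)$, with force $f'$ and data
\[
 \Phi(t,x)-h+h|x-z|^2/R^2.
\]
Say that it \emph{fails} if it ever exceeds its data by more than $h$. By tilt symmetry and monotonicity in the force, this has probability at most $q$.

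Suppose that none of the local dynamics centered at $z$ fails. We claim that the inequality $u\le\Phi$ cannot be violated first at $z$. Indeed, before the first violation, $u$ is below the local data at time $mT$, and also on $\Lambda\setminus(z+\Lambda_R)$. It is below them outside $\Lambda$ because $g\ge h$. So $u$ is below the local dynamics, which is at most $\Phi$ at $z$.

Since $\Phi\le v't+h+\max g$, the choice $g=h$ gives
\begin{equation}\label{eq:patch1}
 q(\bar R,f',v',2h,MT)\le4\bar R^2Mq.
\end{equation}

\textbf{Step 2 (one defect).} Let $1\le\kappa\le h$. For each integer $|j|<\bar R$, choose a function $g_j$ of the first coordinate with
\[
 \Delta g_j=-8\kappa\one_{|x_1-j|<2R},\qquad h\le g_j\le h+C\kappa R\bar R\quad\text{on }\{|x|_\infty\le\bar R\}.
\]
Call $z$ \emph{bad} if a local dynamics centered at $z$ fails for some $m$ and some $g_j$. This has probability at most $2\bar RMq$, and two sites with $|z-z'|_\infty\ge2R$ are bad independently. So, except with probability $(8\bar R^3Mq)^2$, all bad sites lie in one strip $|x_1-j|<2R$. We use the corresponding barrier $\Phi$.

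Consider a ring at time $t$ at a site $x$ of this strip. If the neighbors were equal to $\Phi$, the parameter $m$ in \eqref{eq:heatbath} would be at most $\Phi(t,x)+1/4-2\kappa$. By \eqref{eq:onesite}, the new value would be at most $\Phi(t,x)-\kappa$, except with probability $Ce^{-c\kappa}$. Suppose that this holds for all $j$ and all rings, and that every clock rings in every time interval of length $\kappa$. The barrier starts above $\kappa$ and decreases at speed at most one. By monotonicity, the first violation cannot occur in the strip either. Hence
\begin{equation}\label{eq:patch2}
 q(\bar R,f',v',2h+C\kappa R\bar R,MT)\le(8\bar R^3Mq)^2+C\bar R^3(1+MT)e^{-c\kappa}.
\end{equation}

\textbf{Step 3 (iteration).} Return to the parameters of the statement, and define
\[
 R_1=R^{30},\qquad R_{k+1}=\lceil R_k^{3/2}\rceil,\qquad h_k=R_k^{1.9},\qquad T_k=TR_k^3.
\]
Let $f_1=f-4h/R^2$, $v_1=v+h/T$, and then $f_{k+1}=f_k-4h_k/R_k^2$, $v_{k+1}=v_k+h_k/T_k$. For all $k$ we have $f_k\ge f-5h/R^2$ and $v_k\le v+2h/T$. Put $q_k=q(R_k,f_k,v_k,h_k,T_k)$.

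By \eqref{eq:patch1}, $q_1\le R_1^{-100}$. Apply \eqref{eq:patch2} with $\kappa=R_k^{1/4}$ and $M=R_{k+1}^3$. We have $2h_k+C\kappa R_kR_{k+1}\le h_{k+1}$ and $\log T\le R_k^{1/8}$, so
\[
 q_{k+1}\le CR_k^{18}q_k^2+\exp(-cR_k^{1/4}).
\]
By induction, $q_k\le R_k^{-100}$ for all $k$.

Finally let $t$ be a large integer, with $R_k^4\le t<R_{k+1}^4$. Except with probability $e^{-t}$, no chronological path of rings joins the boundary of $\Lambda_{Ct}$ to the origin before time $t$. In that case the boundary data do not affect the origin. By \eqref{eq:patch1} at scale $R_k$, the infinite dynamics with force $f-5h/R^2$ satisfies
\[
 u_s(0)\le(v+2h/T)s+2\sqrt t\qquad\text{for all }s\le t,
\]
except with probability $e^{-t}+Ct^3R_k^{-100}\le t^{-2}$. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\section{Equilibrium estimates}\label{sec:eq}

In this section $\Lambda\subset\Lambda_R$, the boundary values are zero, and there is no force. We need to vary the law of the disorder. Let $U=(U_x)$ be independent, centered, continuous Gaussian processes with stationary increments and $\Var U_x(y)=O(1+|y|)$. Write $\pi=\pi_U$ for the Gibbs measure, $Z(U)$ for its partition function, and $Z_D(U)$ for the partition function restricted to $\|u\|\le D$. The logarithms of these are integrable, by Jensen's inequality.

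We call $U$ \emph{admissible} if $U_x(0)=0$ and the spectral density of each $U_x$ is within a factor $4$ of that of $V_x$. Then $\Var U_x(y)\le C|y|^{2H_+}$. All estimates for admissible $U$ are uniform in $U$.

\subsection{Linear response and height.}
For $s$ supported in $\Lambda$, let $U^s_x=U_x(\cdot+s(x))$, and let $\pi^s\propto e^{\langle\nabla s,\nabla u\rangle}\pi$ be the Gibbs measure with force $-\Delta s$. Substituting $u\mapsto u-s$ gives
\begin{align}
 \log\pi\big[e^{\langle\nabla s,\nabla u\rangle}\big]&=\tfrac12|\nabla s|^2+\log Z(U^s)-\log Z(U),\label{eq:tilt}\\
 Z(U)\,\pi\big(\|u\|\le D,\ \langle\nabla s,\nabla u\rangle\ge|\nabla s|^2\big)&\le e^{-|\nabla s|^2/2}Z_{D+\|s\|}(U^s).\label{eq:shift}
\end{align}
Given the disorder off the support of $s$, the variables $\log Z_D(U^s)$ and $\log Z_D(U)$ have the same mean, for any $D\le\infty$. We often take $s$ proportional to $G_B(x,\cdot)$, using
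\[
 \langle\nabla G_B(x,\cdot),\nabla u\rangle=(u-\Harm_Bu)(x),\qquad|\nabla G_B(x,\cdot)|^2=\|G_B(x,\cdot)\|=G_B(x,x).
\]
As a function of the disorder on a set $B$, $\log Z_D(U)$ is Lipschitz for the Cameron--Martin norm, with constant
\begin{equation}\label{eq:lip}
 \sup_{\|u\|\le D}\Big(\sum_{x\in B}\Var U_x(u(x))\Big)^{1/2}.
\end{equation}
It therefore has Gaussian concentration at this scale, given the remaining disorder.

\begin{lem}\label{lem:response}
We have $\E\pi^s[u]=s$ and $\E\Ent(\pi^s\mid\pi)=\frac12|\nabla s|^2$. Moreover, for $x\in\Lambda$,
\begin{align}
 \E(\pi\otimes\pi)\big[(u^2(x)-u^1(x))^2\big]&=2G_\Lambda(x,x),\label{eq:thermal}\\
 \E(\pi\otimes\pi^s)\big[|u^2(x)-u^1(x)|\big]&\le C(1+\|\Delta s\|_{\ell^1})\log R.\label{eq:L1}
\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:tilt} and Jensen's inequality, $\pi[u]$ is integrable and $\E\pi[\langle\nabla s,\nabla u\rangle]\le\frac12|\nabla s|^2$ for all $s$. So $\E\pi[u]=0$. Tilt symmetry gives $\E\pi^s[u]=s$, and then \eqref{eq:tilt} gives the entropy.

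For $s=tG_\Lambda(x,\cdot)$, the derivative of $\pi^s[u(x)]$ in $t$ is $\Var_{\pi^s}u(x)$. The mean of this variance does not depend on $t$, and \eqref{eq:thermal} follows.

Let $\bar s=G_\Lambda(-\Delta s)_+$. Then $\pi^{\bar s}$ dominates both $\pi$ and $\pi^s$. So the Wasserstein distance between the laws of $u(x)$ under $\pi$ and $\pi^s$ has mean at most $2\bar s(x)-s(x)\le C\|\Delta s\|_{\ell^1}\log R$. Together with \eqref{eq:thermal}, this gives \eqref{eq:L1}.
\end{proof}

\begin{lem}\label{lem:height}
Let $U$ be admissible, $D\ge R^\zeta\log^2R$ and $\lambda_D=D^{2-H_+}/(R\log R)$. With probability at least $1-e^{-c\lambda_D^2}$,
\[
 \pi(\|u\|>D')\le\exp(-cD'^2/\log R)\qquad\text{for all }D'\ge D.
\]
Moreover $\E\log Z(U)\le\E\log Z_D(U)+1$.
\end{lem}

\begin{proof}
Note that $\lambda_D\ge\log^2R$. Let $m(D)=\E\log Z_D(U)$, and let $\kappa_D=c_0D^2/\log R$, with $c_0$ such that $\kappa_D\le D^2/(2\max G_\Lambda)$. By \eqref{eq:shift},
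\[
 Z_{2D}(U)-Z_D(U)\le e^{-\kappa_D}\sum_sZ_{4D}(U^s),
\]
where $s$ ranges over the functions $\pm DG_\Lambda(x,\cdot)/G_\Lambda(x,x)$. The logarithms of all these partition functions concentrate at scale $RD^{H_+}=C\kappa_D/\lambda_D$. Suppose that
\begin{equation}\label{eq:down}
 m(4D)-m(2D)\le\kappa_D/4.
\end{equation}
Then, with probability at least $1-e^{-c\lambda_D^2}$,
\begin{equation}\label{eq:shell}
 Z_{2D}(U)-Z_D(U)\le e^{-\kappa_D/3}Z_{2D}(U).
\end{equation}
By concentration this forces $m(2D)-m(D)\le CRD^{H_+}$, which implies \eqref{eq:down} for $D/2$. Since $m$ is increasing and bounded, \eqref{eq:down} holds for all large $D$. By downward induction it holds in the whole range.

Summing \eqref{eq:shell} over the scales $2^kD$ gives the first claim. Next, $\log(Z_{2D}/Z_D)$ has $L^2$ norm at most $CRD^{H_+}$. So \eqref{eq:shell} gives $m(2D)-m(D)\le2e^{-\kappa_D/3}+CRD^{H_+}e^{-c\lambda_D^2}$. Summing again gives the second claim.
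\end{proof}

\subsection{Local regularity.}
We now fix the scales used until the end of Section \ref{sec:upper}. Let
\[
 \zeta_-=\frac1{2-H},\qquad\tau=\frac{1-\zeta}{\zeta(1-H)}.
\]
Thus $(\zeta_-,\tau)=(\zeta,1)$ in case (LR), and $(\zeta_-,\tau)=(2/5,2/3)$ in case (SR). Fix a small $\epsilon>0$, let $\eta=\epsilon/1000$, and set
\begin{equation}\label{eq:scales}
\begin{gathered}
 h=R^\zeta\log^8R,\qquad D=h\log^2R,\qquad\cE=h^2\log^2R,\qquad R'=R/\log^2R,\\
 r=R^{\tau-\epsilon},\qquad b=r^{\zeta_--\eta},\qquad\bar b=r^{\zeta+4\eta},\qquad a=b/10,\qquad\ell=a^2R^{-\zeta H_+-\eta}.
\end{gathered}
\end{equation}
The lengths $R',r,\ell$ are rounded down to powers of two. Note that $a\le\bar b\le R^\zeta$, and hence, by \eqref{eq:zeta},
\begin{equation}\label{eq:slope}
 \ell D/R'=o(a).
\end{equation}
In case (LR), all lengths in \eqref{eq:scales} are $R^{1+O(\epsilon)}$ and all heights are $R^{\zeta+O(\epsilon)}$.

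For the rest of this section, $Q\subset\Lambda$ is a dyadic square of side $R'$, and $Q'$ is the concentric square of side $R'/2$. Let $I\subset Q'$ be a dyadic square of side $\rho_0\le R'/8$. For dyadic $\rho\in[\rho_0,R'/8]$, let $B_\rho$ be the union of the dyadic square of side $\rho$ containing $I$ and its eight neighbors. For $x,x'\in I$ there are probability measures $\sigma_\rho$ on $B_\rho$, not depending on $u$, such that
\begin{equation}\label{eq:telescope}
 |u(x)-u(x')|\le C\sum_\rho\frac{\rho_0}\rho\,\sigma_\rho\big[|u-\Harm_{B_\rho}u|\big]+C\frac{\rho_0}{R'}\|u\|.
\end{equation}
To see this, write $u$ as a telescoping sum. In $B_\rho$, the difference $\Harm_{B_\rho}u-\Harm_{B_{2\rho}}u$ is the harmonic extension of $u-\Harm_{B_{2\rho}}u$. The exit laws from $B_\rho$ of walks started at $x$ and $x'$ differ by at most $C\rho_0/\rho$ in total variation.

\begin{lem}\label{lem:increments}
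Let $U$ be admissible. Let $p=2$ in case \textup{(LR)}, and let $p\ge2$ be arbitrary in case \textup{(SR)}. For $x,x'\in I$,
\[
 \big(\E\pi[|u(x)-u(x')|^p]\big)^{1/p}\le C_p\sL\rho_0^\zeta.
\]
\end{lem}

\begin{proof}
Let $B=B_\rho$, $z\in B$, $s=\pm\rho^\zeta G_B(z,\cdot)$ and $Y=\log Z(U^s)-\log Z(U)$. Given the disorder off $B$, $Y$ is centered. In case (SR), \eqref{eq:lip} gives $\|Y\|_{L^p}\le C_p\rho=C_p\rho^{2\zeta}$. In case (LR), by \eqref{eq:tilt}, the derivative of $Y$ with respect to $U_y$ is the difference of the laws of $u(y)$ under $\pi$ and $\pi^s$. The Gaussian Poincar\'e inequality, \eqref{eq:L1} and $2H\le1$ give
\[
 \E Y^2\le C\sum_{y\in B}\E(\pi\otimes\pi^s)\big[|u^2(y)-u^1(y)|^{2H}\big]\le\sL\rho^{2+2\zeta H}=\sL\rho^{4\zeta}.
\]
Also $|\nabla s|^2\le\sL\rho^{2\zeta}$. Any function $X$ satisfies $\pi[X_+^p]\le C_p(1+|\log\pi[e^X]|^p)$. So \eqref{eq:tilt} shows that $(u-\Harm_Bu)(z)$ has $L^p$ norm at most $C_p\sL\rho^\zeta$. By Lemma \ref{lem:height}, $\|u\|$ has $L^p$ norm at most $C_p\sL R^\zeta$. Now apply \eqref{eq:telescope} and use $\zeta<1$.
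\end{proof}

Dyadic squares of side $\ell$ are called \emph{cells}. Let $\cX(u)$ be the union of the cells in $Q'$ on which the oscillation of $u$ exceeds $a/2$. Set $n=\cE a^{-2}\log^8R$.

\begin{lem}\label{lem:cells}
Let $U=V$. W.o.p., outside a set of $\pi$-measure $e^{-3\cE}$, we have $\|u\|\le D$, and $\cX(u)$ has at most $n$ cells.
\end{lem}

\begin{proof}
By Lemma \ref{lem:height}, $\pi(\|u\|>D)\le e^{-4\cE}$ w.o.p. Suppose that $\|u\|\le D$. By \eqref{eq:telescope} and \eqref{eq:slope}, for each cell of $\cX(u)$ there is a scale $\rho$ with
\begin{equation}\label{eq:rough}
 \|u-\Harm_{B_\rho}u\|\ge a_\rho:=\frac{a\rho}{\ell\log^2R}.
\end{equation}
This requires $a_\rho\le2D$. At each scale, split the squares $B_\rho$ into $16$ families of pairwise non-adjacent squares. Let $k=\lceil\cE a_\rho^{-2}\log^2R\rceil$. It suffices to show that fewer than $k$ squares of each family satisfy \eqref{eq:rough}, because each square is associated with $(\rho/\ell)^2$ cells.

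If $k$ squares $B^1,\dots,B^k$ of one family satisfy \eqref{eq:rough}, then $\langle\nabla s,\nabla u\rangle\ge|\nabla s|^2$ for some function
\[
 s=\sum_{i=1}^k\pm a_\rho\frac{G_{B^i}(x_i,\cdot)}{G_{B^i}(x_i,x_i)},\qquad|\nabla s|^2\ge\frac{cka_\rho^2}{\log R}.
\]
There are at most $R^{Ck}$ such functions. Apply \eqref{eq:lip} to the disorder in the $k$ squares. W.o.p., all these functions satisfy
\[
 \log Z_{3D}(V^s)-\log Z_{3D}(V)\le k\rho D^{H_+}\log^2R\le ka_\rho^2/\log^2R.
\]
The last inequality is the reason for our choice of $\ell$. By \eqref{eq:shift}, the event in question has $\pi$-measure at most $R^{Ck}\exp(-cka_\rho^2/\log R)\le e^{-4\cE}$. Sum over the scales and families.
\end{proof}

\subsection{Droplets.}
By \eqref{eq:thermal}, two Gibbs samples typically differ at a site by at most $C\sqrt{\log R}$. The droplet theory of Fisher and Huse \cite{FH} predicts that rare large differences nevertheless carry a substantial part of the variance. We prove a statement of this type.

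\begin{prop}\label{prop:droplet}
Let $U$ be admissible, and write $w=u^2-u^1$. Then
\[
 \frac1{|Q'|}\sum_{x\in Q'}\E(\pi\otimes\pi)\big[w(x)^2\one_{b\le|w(x)|\le\bar b}\big]\ge R^{-2\eta}.
\]
\end{prop}

We first describe the perturbations of the disorder that we use. For $\varphi\in C_c^\infty(\R)$, define a function $\psi_\varphi$ as follows, and put $\bar\varphi=K*\psi_\varphi$. In case (LR), $\psi_\varphi$ is the Riemann--Liouville integral of $\varphi'$ of order $1/2-H$, normalized so that $\bar\varphi=\varphi$. In case (SR), $\psi_\varphi=(\int K)^{-2}K(-\cdot)*\varphi$, so that $\bar\varphi$ is an average of translates of $\varphi$ by at most $C$. In both cases $\psi_\varphi$ vanishes to the left of $\min\operatorname{supp}\varphi-C$, and
\begin{equation}\label{eq:fourier}
 |\hat\psi_\varphi(k)|\le C|k|^{1+2H}|\hat K(k)||\hat\varphi(k)|\le C|k|^{H+1/2}|\hat\varphi(k)|.
\end{equation}
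Here $|\hat K|^2$ is the spectral density of $V_x$. Up to an additive constant, $\bar\varphi$ is a Cameron--Martin vector for $V_x$ of norm at most $\|\psi_\varphi\|_{L^2}$. For admissible $U_x$, its norm is at most twice this.

\begin{proof}[Proof of Proposition \ref{prop:droplet}]
Divide $Q'$ into pairs of squares $B_1$ and $B_2=B_1+(2r,0)$ of side $r$, each pair lying in a dyadic square of side $4r$. It suffices to prove the bound with $Q'$ replaced by $B=B_1\cup B_2$. Call the resulting left-hand side $\Theta$.

Choose $s$ supported within distance $r$ of $B_1$, equal to $1$ on $B_1$ and to $0$ on $B_2$, with $|\Delta s|\le Cr^{-2}$ and $|\nabla s|^2\le C$. Let $w_t=u^2-u^1$, where $(u^1,u^2)$ has law $\pi\otimes\pi^{ts}$. We write $\bP,\bE$ for the average over the disorder and the samples. When no site is indicated, $w_t$ is evaluated at a uniform site of $B$.

The plan is to show that the response $\bE w_t(x)=ts(x)$ must be made of jumps with sizes between $b$ and $\bar b$, and that such jumps are rare if $\Theta$ is small.

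\medskip\noindent\textbf{Step 1 (jumps of a given size).} Let $5b\le z\le\bar b/67$, and suppose that $t=r^{1-\eta}z^{H-1}\ge1$. We claim that
\begin{equation}\label{eq:jump}
 \frac zt\,\bP(z\le|w_t|\le64z)\le\kappa:=Cr^{-\eta}+R^{o(1)}r^\eta\Theta.
\end{equation}
Let $\varphi(y)=z^H\varphi_0(|y|/z)$, where $0\le\varphi_0\le1$ is a fixed smooth function, equal to $1$ on $[1/2,65]$ and supported in $[1/4,66]$. Define
\[
 \Xi(u,u')=\frac1r\sum_{x\in B}\bar\varphi(u'(x)-u(x)),\qquad\Psi(\lambda)=\log\pi\big[e^{\lambda\Xi(u,\cdot)}\big].
\]
Then $0\le\Xi\le M:=2rz^H$, and $\Xi(u,u)=0$. We regard $\Psi$ as a function of $U$ and of a sample $u$ from $\pi$.

For fixed $u$, consider $k_u=(r^{-1}\bar\varphi(\cdot-u(x)))_{x\in B}$. By \eqref{eq:fourier}, it is a Cameron--Martin vector of norm $\varkappa\le C$. Let $X$ be the associated Gaussian linear functional of $U$. Since $\Xi(u,u)=0$, the density of $\pi_{U-\lambda k_u}$ at the point $u$ is $e^{-\Psi(\lambda)}$ times that of $\pi_U$. Apply the Cameron--Martin formula for fixed $u$, and then integrate over $u$. For every $\phi\ge0$ this gives
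\begin{equation}\label{eq:planted}
 \bE\,\phi(U,u)=\bE\Big[\phi(U-\lambda k_u,u)\,e^{\lambda X-\lambda^2\varkappa^2/2-\Psi(\lambda)}\Big].
\end{equation}
Take first $\phi=1$ and $\lambda<0$. As $\Psi(\lambda)\le0$, we get $\bE e^{\lambda X}\le e^{C\lambda^2}$, and so $\bP(X<-y)\le e^{-cy^2}$ for $y>0$. Take next $\phi=\Psi'(0)$, for which $\phi(U-\lambda k_u,u)=\Psi'(\lambda)$. Integrating \eqref{eq:planted} over $\lambda\in[0,1]$ gives
\[
 \bE\Psi'(0)\ge ce^{-y}\,\bE\big[(1-e^{-\Psi(1)})\one_{X\ge-y}\big].
\]
On the other hand $\bE\Psi'(0)\le25M\Theta/z^2$, because $\bar\varphi$ is supported where $z/5\le|\cdot|\le67z$. With $y=\log^{2/3}R$, we find
\[
 \bE\Psi(1)\le1+M\bP(\Psi(1)\ge1)\le2+R^{o(1)}M^2\Theta/z^2.
\]
The entropy inequality and Lemma \ref{lem:response} now give
\[
 M\bP(z\le|w_t|\le64z)\le\bE\,\Xi(u^1,u^2)\le\E\Ent(\pi^{ts}\mid\pi)+\bE\Psi(1)\le Ct^2+R^{o(1)}M^2\Theta/z^2.
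\]
Since $M/z=2r^\eta t$, this is \eqref{eq:jump}.

\medskip\noindent\textbf{Step 2 (summing over the sizes).} Define $z_0$ by $16z_0=r^{1-\eta}z_0^{H-1}$, so that $z_0$ is of order $r^{(1-\eta)\zeta_-}$. Set
\[
 z_k=4^{k/(1-H)}z_0,\qquad t_k=r^{1-\eta}z_k^{H-1}=4^{-k}\cdot16z_0,\qquad\sigma=r^{\zeta+2\eta}.
\]
Let $J\le C\log R$ be the first index with $z_J\ge r^\eta\sigma$. Then \eqref{eq:jump} applies to $(z_k,t_k)$ for all $k\le J$, and $4z_{k+1}\le64z_k$. Put
\[
 P_k=\frac1{t_k}\bP(|w_{t_k}|\ge z_k),\qquad N_k=\frac1{t_k}\bE\min\big((|w_{t_k}|-z_k)_+,\sigma\big).
\]
Insert independent samples from the measures $\pi^{it_{k+1}s}$, $i=1,2,3$. This writes $w_{t_k}$ as a sum of four terms. By tilt symmetry, each has the law of $w_{t_{k+1}}$ under $\bP$. Therefore
\[
 P_k\le\kappa/z_k+P_{k+1},\qquad N_k\le\min(64z_k,\sigma)P_k+N_{k+1}.
\]
By \eqref{eq:L1}, $P_J\le C\log R/z_J$, and clearly $N_J\le\sigma P_J$. Hence $P_k\le C\kappa/z_k+C\log R/z_J$, and
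\begin{equation}\label{eq:N0}
 N_0\le\sL(\kappa+r^{-\eta}).
\end{equation}

\medskip\noindent\textbf{Step 3 (the response).} For $x\in B_1$ and $x'=x+(2r,0)$, the variable $Y=w_{t_0}(x)-w_{t_0}(x')$ has mean $t_0$. Moreover
\[
 |Y|\le\min(|w_{t_0}(x)|,\sigma)+\min(|w_{t_0}(x')|,\sigma)+|Y|^p/\sigma^{p-1}.
\]
By Lemma \ref{lem:increments} and tilt symmetry, $Y$ has $L^p$ norm at most $C_p\sL r^\zeta$. So the last term has mean $o(t_0)$, if we take $p=2$ in case (LR) and $p$ large in case (SR). Averaging over $x$ gives $t_0\le2z_0+2t_0N_0+o(t_0)$, and hence $N_0\ge1/4$. By \eqref{eq:N0} and the definition of $\kappa$, we get $\Theta\ge r^{-\eta}R^{-o(1)}\ge R^{-2\eta}$.
\end{proof}

\subsection{The noise ahead of the interface.}
Choose a smooth $\varphi$ supported in $[b/2,3\bar b]$, with $0\le\varphi(y)\le y^2$, $|\varphi''|\le C$, and $\varphi(y)=y^2$ on $[3b/4,2\bar b]$. Write $\psi=\psi_\varphi$ and $\chi=\bar\varphi$. Then $0\le\chi(y)\le2y^2$, and $\chi(y)\ge y^2/2$ on $[b,\bar b]$. Define
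\[
 \xi_x(y)=\int\psi(s-y)\,W_x(\rd s).
\]
This variable depends only on the noise in $[y+b/3,\infty)$. It satisfies
\begin{equation}\label{eq:cross}
 \Cov\big(V_x(y+z)-V_x(y),\xi_x(y)\big)=\chi(z).
\end{equation}
Put $\omega=\bar b^{2-2H}$. From \eqref{eq:fourier}, interpolating between the bounds on $\varphi$ and $\varphi''$, we get
\begin{equation}\label{eq:xi}
 \|\psi\|_{L^2}^2\le C\omega\bar b^2,\qquad\|\psi'\|_{L^2}^2\le C\omega,\qquad|\hat\psi|\le C\omega|\hat K|.
\end{equation}
Since $\tau\zeta(2-2H)=2-2\zeta$, the definitions \eqref{eq:scales} give
\begin{equation}\label{eq:margins}
 \omega\bar b^2\le\omega\cE\le R^{2-\epsilon/3},\qquad R^\epsilon\le n\le\cE,\qquad n\ell^2\le R^2/n.
\end{equation}
Let $S=R^{2-3\eta}$. For a deterministic $u$, a sum of the variables $\xi_x(u(x))$ over any subset of $Q'$ has standard deviation at most $CR^{1}\sqrt\omega\,\bar b\le CR^{2-\epsilon/6}$, which is much smaller than $S$. For states of low free energy the situation is different.

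\begin{prop}\label{prop:bias}
Let $U=V$. W.o.p., outside a set of $\pi$-measure $3e^{-3\cE}$,
\[
 \sum_{x\in Q'\setminus\cX(u)}\xi_x(u(x))\ge S/2.
\]
\end{prop}

\begin{proof}
For $B\subset Q'$ and $t\in\R$, let $U^{t}=V+t\xi\one_B$. By \eqref{eq:cross}, for $x\in B$,
\[
 \Var\big(U^t_x(y)-U^t_x(0)\big)=\Var V_x(y)-2t\big(\chi(y)+\chi(-y)\big)+t^2\gamma(y),
\]
where $\gamma(y)=\Var(\xi_x(y)-\xi_x(0))\le C\omega y^2$. Gaussian integration by parts gives
\begin{equation}\label{eq:interpolation}
 \frac{\rd}{\rd t}\E\log Z(U^t)=\sum_{x\in B}\E(\pi_{U^t}\otimes\pi_{U^t})\Big[-\chi(w(x))+\frac t2\gamma(w(x))\Big].
\end{equation}
(One may first restrict to bounded heights and then pass to the limit, since $\chi$ and $\gamma$ are bounded.)

\medskip\noindent\textbf{Step 1 (the whole square).} Take $B=Q'$ and $0\le t\le t_*=R^{-3\eta}/\omega$. By the last bound in \eqref{eq:xi}, $U^t$ is admissible up to additive constants. Proposition \ref{prop:droplet}, the symmetry of $w$ and \eqref{eq:thermal} bound \eqref{eq:interpolation} by
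\[
 |Q'|\big(-R^{-2\eta}/4+CR^{-3\eta}\log R\big)\le-2S.
\]
By Lemma \ref{lem:height}, $\log Z_D(U^{t_*})-\log Z_D(V)$ has mean at most $1-2t_*S$. By \eqref{eq:lip}, it concentrates at scale $CR(D^{H_+}+t_*\sqrt\omega\,\bar b)\le CRD^{H_+}\le\sL\cE$. By \eqref{eq:margins}, $t_*S\ge R^{\epsilon/4}\cE$. So w.o.p.
\[
 \pi\Big(\|u\|\le D,\ \sum_{x\in Q'}\xi_x(u(x))\le S\Big)\le e^{t_*S}\frac{Z_D(U^{t_*})}{Z_D(V)}\le e^{-3\cE}.
\]

\medskip\noindent\textbf{Step 2 (the exceptional cells).} Let $B$ be a union of at most $n$ cells. Then $|B|\le R^2/n$, and there are at most $R^{Cn}$ such sets. Take $t=\sqrt n/\omega$. Formula \eqref{eq:thermal} does not require admissibility. So by \eqref{eq:interpolation} and Lemma \ref{lem:height}, the mean of $\log Z_D(U^{-t})-\log Z_D(V)$ is at most $1+C|B|(t+t^2\omega)\log R$. By \eqref{eq:lip}, w.o.p. the deviation from the mean is at most
\[
 \sL\sqrt n\,\big(\cE+t\sqrt{|B|\omega}\,\bar b\big)
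\]
for all these sets at once. Dividing by $t$ and using \eqref{eq:margins},
\[
 \frac1t\log\frac{Z_D(U^{-t})}{Z_D(V)}\le\sL\Big(\frac{R^2}{\sqrt n}+\omega\cE+R\sqrt\omega\,\bar b\Big)\le\frac S4.
\]
By Markov's inequality, the event that $\|u\|\le D$ and $\sum_{x\in B}\xi_x(u(x))\ge S/2$ for some such $B$ has $\pi$-measure at most $R^{Cn}e^{-tS/4}\le e^{-3\cE}$. Combine the two steps with Lemma \ref{lem:cells}.
\end{proof}

\section{Upper bound on the velocity}\label{sec:upper}

We keep the scales \eqref{eq:scales}. The height of the barrier will be
\[
 \delta=\frac{\cE\ell^2}{9R^2}.
\]
By \eqref{eq:zeta}, we have $R^{\alpha-C\epsilon}\le\delta\le a^2R^{-\eta}$ with an absolute constant $C$, where
\begin{equation}\label{eq:alpha}
 \alpha=4\tau\zeta_--2\zeta=\begin{cases}2\zeta&\text{in case (LR)},\\1/15&\text{in case (SR)}.\end{cases}
\end{equation}

\begin{prop}\label{prop:pinning}
Let $f=21h/R^2$. Then $q(R,f,0,4h,e^{\delta/2})$ is negligible.
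\end{prop}

\subsection{Constructing the barrier.}
Fix $\Lambda\subset\Lambda_R$. In this section $\pi$ is the Gibbs measure in $\Lambda$ with force $f$ and zero boundary values, and cells are intersected with $\Lambda$. There are at most $\cE/\delta$ cells.

A \emph{ceiling} is a function $\Gamma\ge h$ on $\Lambda$ which is constant on cells. Let $\pi_\Gamma=\pi(\cdot\mid u\le\Gamma)$. A cell $I$ is \emph{unstable} for $\Gamma$ if
\[
 \pi_\Gamma\big(\max_Iu>\Gamma|_I-a\big)\ge e^{-\delta}.
\]
Start from $\Gamma=h$, and repeatedly raise the ceiling by $1$ on the first unstable cell, in a fixed order. Stop as soon as one of the following occurs:
\begin{itemize}
\item[(a)] all cells of some dyadic square $Q\subset\Lambda$ of side $R'$ have been raised;
\item[(b)] $\max\Gamma>3h$;
\item[(c)] no cell is unstable.
\end{itemize}

\begin{lem}\label{lem:stop}
W.o.p., the final ceiling satisfies neither \textup{(a)} nor \textup{(b)}.
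\end{lem}

\begin{proof}
\textbf{Step 1 (excluding (b)).} Consider a ceiling for which (a) does not hold. Choose one site with $\Gamma=h$ in each dyadic square $Q\subset\Lambda$ of side $R'$, and let $\Lambda'$ be $\Lambda$ with these sites removed. By conditioning on the removed sites, we see that $\pi_\Gamma$ is dominated by the Gibbs measure in $\Lambda'$ with force $f$ and boundary values $h$.

Every site is within distance $2R'$ of the complement of $\Lambda'$. So a random walk leaves $\Lambda'$ in mean time at most $CR'^2\log R$, and $fG_{\Lambda'}1\le h/2$. There are at most $\exp(C\log^5R)$ possible sets $\Lambda'$. Apply tilt symmetry and Lemma \ref{lem:height} to all of them, noting that $\lambda_{h/2}\ge\log^{10}R$. W.o.p., all these ceilings satisfy
\[
 \pi_\Gamma(\max u>2h)\le\exp(-ch^2/\log R)<e^{-\delta}.
\]
So a cell at height $2h+a$ or more is never raised, and (b) does not occur.

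\medskip\noindent\textbf{Step 2 (a state of low free energy).} Suppose that the procedure stops with (a). Let $\Gamma$ be the final ceiling and $Q$ the raised square. For each cell $I\subset Q$, the event $\{\max_Iu>\Gamma|_I-a-1\}$ had probability at least $e^{-\delta}$ when $I$ was last raised. By monotonicity in the ceiling, the same is true under $\pi_\Gamma$. These events are increasing. By the FKG inequality, their intersection has $\pi_\Gamma$-probability at least $e^{-\cE}$. Let $\nu$ be $\pi_\Gamma$ conditioned on this intersection.

Let $\pi_0$ be the Gibbs measure without force. By Lemma \ref{lem:height}, w.o.p.
\[
 \pi(u\le\Gamma)\ge\pi(\|u\|\le h)\ge\frac{e^{-4fR^2h}\,\pi_0(\|u\|\le h)}{\pi_0[e^{4fR^2\|u\|}]}\ge e^{-Ch^2\log R}\ge e^{-\cE}.
\]
Then $\nu\le e^{2\cE}\pi$.

Let $g=fG_\Lambda1$. Under $\pi$, the field $u-g$ has the Gibbs law without force for the noises translated by $g$. Apply Proposition \ref{prop:bias} to these noises and to all possible squares $Q$. Sample $u$ from $\nu$, and put $B=Q'\setminus\cX(u-g)$. Up to an event of negligible probability, (a) implies
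\begin{equation}\label{eq:biased}
 \sum_{x\in B}\xi_x(u(x))\ge S/2.
\end{equation}

\medskip\noindent\textbf{Step 3 (the noise is unexplored).} For a deterministic ceiling $\Gamma$, let $\mathcal F_\Gamma$ be generated by the restrictions of the $W_x$ to $(-\infty,\Gamma(x)]$. Since $K$ vanishes on the negative half-line, \eqref{eq:V} shows that $\pi_\Gamma$ is $\mathcal F_\Gamma$-measurable. So is the event that the procedure stops at $\Gamma$, because the ceilings increase. There are finitely many possible ceilings. Therefore, given the final ceiling, $Q$ and the sample $u$, the noises above the ceiling are still independent white noises.

Now $0\le g\le Ch$, so the interior gradient estimate gives $|\nabla g|\le Ch/R'$ on each edge of $Q'$. By \eqref{eq:slope}, the oscillation of $u$ on each cell of $B$ is at most $a$. By the definition of $\nu$,
\[
 u(x)\ge\Gamma(x)-2a-1\ge\Gamma(x)-b/3\qquad\text{for }x\in B.
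\]
Thus the sum in \eqref{eq:biased} involves only noise above the ceiling. Conditionally, it is a centered Gaussian variable with standard deviation at most $CR^{2-\epsilon/6}$. So the probability that both (a) and \eqref{eq:biased} occur is negligible. With Step 2, this shows that (a) has negligible probability.
\end{proof}

\subsection{The escape time.}

\begin{proof}[Proof of Proposition \ref{prop:pinning}]
By Lemma \ref{lem:stop}, w.o.p. there is a ceiling $\Gamma\le3h$, with values in $h+\Z$, which has no unstable cell. By \eqref{eq:onesite}, we may assume that $p_{x,m}(|y-m|>a/3)\le e^{-a^2/9}$ for every $x$ and for $m=\Gamma(x)-a/2$, since there are polynomially many possible values of $m$.

Consider an update at $x$ of a configuration with law $\pi_\Gamma$. If $m\le\Gamma(x)-a/2$ in \eqref{eq:heatbath}, then the new value exceeds $\Gamma(x)$ with probability at most $e^{-a^2/9}$. If $m>\Gamma(x)-a/2$, then given the neighbors, the old value exceeds $\Gamma(x)-a$ with probability at least $1/2$. The cell is stable, so this second case has probability at most $2e^{-\delta}$. Altogether, the update crosses the ceiling with probability at most $3e^{-\delta}$.

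Run the dynamics from $\pi_\Gamma$, and kill it when it first crosses the ceiling. Since $\pi$ is invariant, the law of the killed process is at most $\pi_\Gamma$ at all times. So it is killed before time $e^{\delta/2}$ with probability at most $12R^2e^{-\delta/2}$.

Finally, $\pi_\Gamma$ dominates $\pi_0(\cdot\mid u\le h)$. By Lemma \ref{lem:height}, a sample from $\pi_\Gamma$ is therefore above $-h$ w.o.p. By monotonicity, w.o.p. the dynamics with constant data $-h$ stays below $3h$ until time $e^{\delta/2}$. Translate by $h$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm:LR} and \ref{thm:SR}]
Propositions \ref{prop:pinning} and \ref{prop:criterion} give $v^+(h/R^2)\le8he^{-\delta/2}$ almost surely. Given a small force $f$, take $R=\lfloor f^{-1/(2-\zeta)}\rfloor$, so that $f\le h/R^2$. By monotonicity,
\[
 v^+(f)\le\exp\big(-f^{-\alpha/(2-\zeta)+C\epsilon}\big).
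\]
By \eqref{eq:alpha}, $\alpha/(2-\zeta)$ is $\mu$ in case (LR) and $2/45$ in case (SR). Here $C$ is absolute and $\epsilon$ is arbitrarily small.
\end{proof}

\section{Lower bound on the velocity}\label{sec:lower}

This section uses only Lemma \ref{lem:height} and the results of Section \ref{sec:box}; the scales \eqref{eq:scales} are no longer in force. Fix a small $\epsilon>0$, and let
\[
 A_0=R^\zeta\log^2R,\qquad\cK=R^{2\zeta+5\epsilon}.
\]
Write $\pi^{(y)}$ for the Gibbs measure in $\Lambda$ with no force and constant boundary value $y$. For each deterministic $y$, Lemma \ref{lem:height} shows that w.o.p.
\begin{equation}\label{eq:flat}
 \pi^{(y)}(\|u-y\|>D)\le\exp(-cD^2/\log R)\qquad\text{for all }D\ge A_0.
\end{equation}

\subsection{Relaxation in a box.}

\begin{prop}\label{prop:relax}
There are $A\in[A_0,CA_0]$ and $T_*\in[R,e^{C\cK}]$ with the following property. For any $\Lambda\subset\Lambda_R$, consider the dynamics in $\Lambda$ with no force and zero boundary values, started from the constant $-R^{10}$. W.o.p., it is above $-A$ at time $T_*$.
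\end{prop}

\begin{proof}
Let $r_k=2\lceil R^\epsilon\rceil^k$. We prove by induction on $k$ that the statement holds, with some $A_k\le C_kA_0$ and $T_k\le e^{C_k\cK}$, for the sets $\Lambda\subset\Lambda_R$ contained in an open lattice square of side $r_k$. The number of steps is bounded in terms of $\epsilon$. For $k=0$ the set is a single site, which is at equilibrium after one ring, so $T_0=R$ works. Assume the statement for $k$, and let $\Lambda$ lie in a square of side $r_{k+1}$.

\medskip\noindent\textbf{Step 1 (motion under an auxiliary force).} Consider the four grids of horizontal and vertical lines with spacing $r_k$ and offsets in $\{0,r_k/2\}^2$. Let $F>0$ and $g_0=0$. For $i=1,\dots,4$, let $g_i$ equal $g_{i-1}$ on the $i$th grid, and solve $\Delta g_i+F=0$ off this grid. Each $g_i$ satisfies $\Delta g_i+F\ge0$, so the sequence is increasing. Every site is at distance at least $r_k/4$ from one of the grids. Hence $cFr_k^2\le g_4\le CFr_k^2$. We choose $F=CA_k/r_k^2$ so that
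\[
 5A_k\le g_4\le A/2,\qquad\text{where }A=A_{k+1}=C'A_k.
\]

Let $P_i$ be the kernel which runs the dynamics with force $F$ for time $T_k$, updating only the sites of $\Lambda$ off the $i$th grid. Suppose that $u\ge y$, for a deterministic level $y\le-A/2$. We claim that w.o.p. $u\ge y+g_i-iA_k$ after $P_1,\dots,P_i$ have been applied. Indeed, in each square of the $i$th grid, the boundary values are at least $y+g_i-(i-1)A_k$, and the initial values are at most $A$ below this function. Subtracting it removes the force, and the induction hypothesis applies.

So four steps raise the level by $A_k$. Repeating them, we get a product $\mathsf P$ of at most $R^{11}$ kernels $P_i$ which w.o.p. takes the constant $-R^{10}$ into the set
\[
 \mathcal A=\{u\ge-A/2\}.
\]
From now on we fix a disorder for which this last event has probability at least $3/4$, and for which \eqref{eq:flat} holds with $y\in\{0,-3A/4,-3A,-5A\}$. This excludes an event of negligible probability.

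\medskip\noindent\textbf{Step 2 (removing the force).} Let $\nu_0$ be $\pi^{(-5A)}$ conditioned on $-6A\le u\le-4A$. Let $\nu_t$ be its evolution under the dynamics with no force and zero boundary values. Write $\Pi_x$ and $\Pi_x^F$ for the update kernels at $x$ with forces $0$ and $F$.

The density of $\nu_0$ with respect to $\pi^{(0)}$ is at most $\exp(R^C)$, by \eqref{eq:flat} and the form of the boundary term. The entropy $\Ent(\nu_t\mid\pi^{(0)})$ decreases at rate at least $\sum_x\Ent(\nu_t\mid\nu_t\Pi_x)$. Let $T'=(T_ke^{3\cK})^4$. By Pinsker's inequality, there is a time $t\le T'$ at which $\nu=\nu_t$ satisfies
\[
 \|\nu-\nu\Pi_x\|_{\rm TV}\le R^CT'^{-1/2}\qquad\text{for all }x.
\]

Put $L(u)=\exp(F\sum_xu(x))$. We have $\nu_0\le2\pi^{(-5A)}$. Any sequence of updates applied to $\pi^{(-5A)}$ gives a law which is stochastically between $\pi^{(-5A)}$ and $\pi^{(0)}$. Since $F|\Lambda|\le CR^{2\epsilon}A$, \eqref{eq:flat} gives
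\[
 \nu[L^{\pm2}]+(\nu\Pi_x)[L^{\pm2}]\le\exp(CR^{4\epsilon}A^2\log R)\le e^{\cK}.
\]
In particular $\nu[L]\ge e^{-\cK}$. Let $\nu^F=L\nu/\nu[L]$. The measure $L\cdot(\nu\Pi_x)$ is exactly invariant under $\Pi_x^F$. By the Cauchy--Schwarz inequality,
\[
 \|\nu^F-\nu^F\Pi_x^F\|_{\rm TV}\le\frac{2\|L\nu-L\cdot(\nu\Pi_x)\|_{\rm TV}}{\nu[L]}\le R^Ce^{2\cK}T'^{-1/4}=\frac{R^Ce^{-\cK}}{T_k}.
\]
The kernel $\mathsf P$ performs on average at most $R^CT_k$ updates, so $\|\nu^F-\nu^F\mathsf P\|_{\rm TV}=o(1)$. By \eqref{eq:flat} and Cauchy--Schwarz, $\nu^F(\min u<-R^{10})=o(1)$. Step 1 and monotonicity now give $\nu^F(\mathcal A)\ge1/2$. Using Cauchy--Schwarz once more, we get $\nu(\mathcal A)\ge e^{-4\cK}$.

Recall that $\nu_0$ is supported below $-4A$. So, from any configuration above $-4A$, the dynamics without force is in $\mathcal A$ at time $t$ with probability at least $e^{-4\cK}$.

\medskip\noindent\textbf{Step 3 (repeated attempts).} Start the dynamics from $-2A$, and observe it at the times $jt$ with $0\le j\le J=\lceil e^{5\cK}\rceil$. Compare it with the stationary dynamics with boundary value $-3A$. At each of these times, it is above $-4A$ except with negligible probability. By Markov's inequality, w.o.p. this happens for at least half of the indices $j<J$. By Step 2 and the Markov property, the probability that $J/2$ such attempts all miss $\mathcal A$ is at most $(1-e^{-4\cK})^{J/2}$. So w.o.p. the dynamics is in $\mathcal A$ at one of the observation times.

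From the first such time on, compare it with a fresh stationary dynamics with boundary value $-3A/4$. At any given time, the latter lies in $[-A,-A/2]$ except with negligible probability. So w.o.p. our dynamics is above $-A$ at the deterministic time $JT'$.

By translation and monotonicity in the boundary values, the dynamics goes in the same way from $-(j+2)A$ to above $-(j+1)A$, for each $j\ge0$. Chaining $R^{10}$ of these steps proves the statement for $k+1$, with $T_{k+1}=R^{10}JT'$.
\end{proof}

\subsection{Following a moving boundary.}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm:LR} and \ref{thm:SR}]
Let
\[
 v=A/T_*,\qquad h=R^{\zeta+3\epsilon},\qquad T=10h/v.
\]
Consider the dynamics in $\Lambda\subset\Lambda_R$ with no force and data $vt$. During $[jT_*,(j+1)T_*]$, its boundary values are at least $jA$. By Proposition \ref{prop:relax} and induction on $j$, w.o.p. $u_{jT_*}\ge(j-2)A$ for all $j\le T/T_*$. The number of these indices is at most $R$.

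During the $j$th interval, compare $u$ with the stationary dynamics with boundary value $(j-3)A$. W.o.p. the latter starts below $(j-2)A$. By \eqref{eq:flat} and a union bound over the rings, it goes below $(j-3)A-h/2$ with probability at most
\[
 CR^2T_*\exp(-ch^2/\log R).
\]
This is negligible, since $h^2=R^\epsilon\cK$. So w.o.p. $u_t\ge vt-h$ for all $t\le T$.

By reflection, $q(R,0,-v,h,T)$ is negligible. Apply Proposition \ref{prop:criterion} and reflect again. Almost surely,
\[
 v^-(5h/R^2)\ge v-2h/T=\frac{4v}5\ge\exp(-CR^{2\zeta+5\epsilon}).
\]
Given a small force $f$, take the least $R$ with $5R^{\zeta+3\epsilon-2}\le f$. By monotonicity,
\[
 v^-(f)\ge\exp\big(-Cf^{-(2\zeta+5\epsilon)/(2-\zeta-3\epsilon)}\big).
\]
As $\epsilon\downarrow0$, the exponent tends to $2\zeta/(2-\zeta)$. This is $\mu$ in case (LR) and $2/3$ in case (SR).
\end{proof}

\end{document}
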